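\documentclass[oneside, 10pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, mathtools, fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
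\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\pl}{\mathrm{pl}}
\newcommand{\Gpl}{\Gamma^{\mathrm{pl}}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Kbar}{\overline{K}}

\begin{document}
\title{The plectic conjecture for Hilbert modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the \'etale cohomology complex of the tower of Hilbert modular varieties over a totally real field \(F\), with coefficients in \(\Z/\ell^s\), lifts canonically and Hecke-equivariantly to the derived category of the full plectic Galois group. There is no restriction on \(F\), on \(\ell\) or on the level, and torsion and Eisenstein classes are included. The main tool is a rigidity theorem: at infinite level, the symmetries of the complex are exactly the symmetries of its middle cohomology group.
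\end{abstract}

\tableofcontents

\section{Introduction}

This article concerns the extra symmetries which Nekov\'a\v{r} and Scholl \cite[\S6]{NS} expect to find in the cohomology of Shimura varieties attached to restrictions of scalars. Their plectic conjecture predicts that the \'etale cohomology complex, with its Galois action, lifts canonically to a complex of representations of a much larger group. In the theory of complex multiplication this larger group appears in Nekov\'a\v{r}'s extended half-transfers \cite{NekCM} and in Blake's plectic Taniyama group \cite{Blake}. Our purpose is to construct the lift in the basic case of positive dimension, that of Hilbert modular varieties, and to do so integrally.

Throughout, \(F\subset\Qbar\) is a totally real field of degree \(r\geq2\) with ring of integers \(\cO\), and \(\Sigma=\Hom(F,\Qbar)\). The plectic Galois group is
\[ \Gpl=\Aut_F(F\otimes_\Q\Qbar)\simeq S_\Sigma\ltimes\Gamma_F^\Sigma , \]
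and it contains \(\Gamma_\Q=\Gal(\Qbar/\Q)\). A representation \(\rho\) of \(\Gamma_F\) on \(V\) gives a representation \(\rho^\pl\) of \(\Gpl\) on \(V^{\otimes\Sigma}\), whose restriction to \(\Gamma_\Q\) is the tensor induction of \(\rho\). For \(K\subset\GL_2(\mathbb{A}_{F,f})\) compact open, let \(Y_K\) be the base change to \(\Qbar\) of the Shimura variety of \(\mathrm{Res}_{F/\Q}\GL_2\) of level \(K\). The limit \(Y_\infty=\varprojlim Y_K\) has an action of \(\cG\times\Gamma_\Q\), where \(\cG=\GL_2(\mathbb{A}_{F,f})/\overline{F^\times}\). We write \(\Kbar\) for the image of \(K\) in \(\cG\).

Fix any prime \(\ell\). For a locally profinite group \(G\), let \(D(G)\) be the derived category of smooth representations of \(G\) over \(A=\Z/\ell^s\). We put
\[ \cH_s=R\Gamma_{\text{\'et}}(Y_\infty,\Z/\ell^s)\in D^b(\cG\times\Gamma_\Q),\qquad \Pi_s=H^r(\cH_s). \]
For a cuspidal automorphic representation \(\pi\) of parallel weight two, let \(\rho_\pi\) be its two-dimensional \(\ell\)-adic representation of \(\Gamma_F\), and let \(H_\pi=\Hom_\cG(\pi_f,\varinjlim_KH^r(Y_K,\Qbar_\ell))\). This space has dimension \(2^r\). \\

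\textbf{Earlier work.} Brylinski and Labesse \cite{BL} identified the semisimplification of \(H_\pi\) with the tensor induction of \(\rho_\pi\), and Nekov\'a\v{r} \cite{NekES} proved that \(H_\pi\) is semisimple. Davidescu and Scholl \cite{DS} computed the extensions coming from the boundary. They deduced that the Galois action on the groups \(H^i(Y_K,\Qbar_\ell)\) extends to \(\Gpl\), although not canonically on the cuspidal part. Leonhardt \cite{Leo} studied plectic actions on CM points and on connected components. At the level of complexes, Li-Huerta proved the analogue of the conjecture over function fields \cite{LH1} and for local Shimura varieties \cite{LH2}, with applications to the decomposition group at one prime.

The closest result to ours is due to Jiang and Pan \cite{JP}. Using partial Sen operators, they construct an action of \(\Gpl\) on the locally analytic vectors of rational completed cohomology in degree \(r\), localised at a strongly irreducible Galois representation satisfying a condition on its Hodge--Tate--Sen weights. \\

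\textbf{This article.} Our main result is the following.

\begin{theorem}\label{main}
There are objects \(\cH_s^\pl\in D^b(\cG\times\Gpl)\) for \(s\geq1\), together with isomorphisms
\[ \cH_s^\pl|_{\cG\times\Gamma_\Q}\simeq\cH_s,\qquad \cH_{s+1}^\pl\otimes^{L}_{\Z/\ell^{s+1}}\Z/\ell^s\simeq\cH_s^\pl \]
compatible with the usual reduction maps, such that \(H_\pi\simeq\rho_\pi^\pl\) for the resulting action of \(\Gpl\) and every \(\pi\). Such a system is unique up to unique isomorphism.
\end{theorem}

\begin{corollary}\label{finite}
Let \(K\) be sufficiently small (a level in the sense of \S2). Let \(L\) be a continuous \(\Kbar\)-module which is finitely generated over \(\Z_\ell\), for example a lattice in an algebraic representation. Then the complexes \(R\Gamma(Y_K,L/\ell^s)\) lift canonically to \(D^b(\Gpl)\). The lifts are compatible with change of \(s\), with maps of coefficients and with Hecke correspondences. In particular \(\Gpl\) acts on every \(H^i(Y_K,L)\), and on integral completed cohomology in every degree.
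\end{corollary}

The action is the predicted one on Hecke eigenspaces, including those modulo \(\ell\), and on connected components.

\begin{corollary}\label{eigen}
(i) Let \(k\) be a finite extension of \(\FF_\ell\) or \(\Q_\ell\), and let \(\rho:\Gamma_F\to\GL_2(k)\) be continuous, absolutely irreducible and unramified almost everywhere. Let \(H\) be \(H^i(Y_K,L)\otimes_{\Z_\ell}k\), or a completed cohomology group tensored with \(k\). Then the subspace of \(H\) on which \(T_\fp=\tr\rho(\Frob_\fp)\) for almost all \(\fp\) is a direct sum of copies of \(\rho^\pl\).

(ii) The group \(\Gpl\) acts on \(H^0(Y_\infty,\Z_\ell)\) through the product map \(S_\Sigma\ltimes\Gamma_F^\Sigma\to\Gamma_F^{ab}\), where \(\Gamma_F^{ab}\) acts on \(\pi_0(Y_\infty)\) by class field theory.
\end{corollary}

The passage from cohomology groups to complexes rests on a statement which does not mention the plectic group. For a profinite group \(\Gamma\), a \emph{lift} of \(\cH_s\) is an object of \(D^b(\cG\times\Gamma)\) with an isomorphism between its image in \(D^b(\cG)\) and \(\cH_s\).

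\begin{theorem}\label{rigid}
The complex \(\cH_s\) has no cohomology above degree \(r\). For every profinite group \(\Gamma\):
\begin{enumerate}
\item if \(X,X'\) are lifts of \(\cH_s\), then \(\Hom(X,X'[i])=0\) for \(i<0\), and \(\Hom(X,X')=\Hom_{\cG\times\Gamma}(H^r(X),H^r(X'))\);
\item every smooth action of \(\Gamma\) on \(\Pi_s\) commuting with \(\cG\) comes from a lift of \(\cH_s\).
\end{enumerate}
\end{theorem}

The reason is that cohomology below the middle degree has infinite codimension once the level is allowed to grow at all primes. We prove this in \S\S3--4 with auxiliary primes of Taylor--Wiles type \cite{TW}. The argument owes much to the study of codimension in completed cohomology by Calegari and Emerton \cite{CE}, to the use of perversity and affineness in \cite{CS,CT}, and to the calculation of nearby cycles at \(\Gamma_1(q)\)-level in \cite{HR}.

It remains to act on \(\Pi_s\). In \S5 we show that an endomorphism of the system \((\Pi_s)\) is determined by its effect on generic cusp forms. Limits of partial Frobenius maps then give the action of an open subgroup of \(\Gpl\). Here we use Nekov\'a\v{r}'s way of identifying partial Frobenii from their congruence relations \cite{NekES}; a reduction to a dense set of classical forms is also central to \cite{JP}. The remaining elements of \(\Gpl\), notably the transpositions, are given by formulas with poles along the locus of reducible Galois representations. In \S6 we use global units, in the spirit of Skinner and Wiles \cite{SW}, to show that this locus has codimension at least two in a suitable sense. In \S7 we remove the poles.

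The functoriality proved here is functoriality in the level, the coefficients and the Hecke action. Nekov\'a\v{r} and Scholl also expect functoriality for morphisms between different Shimura data, such as the inclusion of CM points. We do not prove that, and so we do not construct their conjectural higher rank Euler systems.

\section{Plectic Galois theory and cusp forms}

Let \(F'\) be the Galois closure of \(F\), and put \(\Gamma'=\Gamma_{F'}\). Choose \(\iota_v\in\Gamma_\Q\) extending each \(v\in\Sigma\). This fixes the isomorphism \(\Gpl\simeq S_\Sigma\ltimes\Gamma_F^\Sigma\) \cite[\S2]{Blake}. We write \(x_{[v]}\) for an element \(x\in\Gamma_F\) placed in the factor \(v\), and \(\sigma_{vw}\) for a transposition. An element \(\gamma\in\Gamma'\subset\Gamma_\Q\) corresponds to \(\prod_v(\iota_v^{-1}\gamma\iota_v)_{[v]}\). For a representation \(\rho\) of \(\Gamma_F\), put \(\rho^v(\gamma)=\rho(\iota_v^{-1}\gamma\iota_v)\) for \(\gamma\in\Gamma'\). In \(\rho^\pl\) the symmetric group permutes the tensor factors with no sign.

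\begin{lemma}\label{gram}
Let \(x_1,\dots,x_4,y_1,\dots,y_4,z\) be \(2\times2\) matrices over a commutative ring \(R\). Let \(d\) be the determinant of the matrix \((\tr x_iy_j)\), and let \((m_{ji})\) be its adjugate. If \(\sigma\) is the flip of \(R^2\otimes R^2\), then
\[ d\,z=\sum_{i,j}m_{ji}\tr(zy_j)\,x_i,\qquad d\,\sigma=\sum_{i,j}m_{ji}\,x_i\otimes y_j . \]
If \(x_1=y_1=1\), then \(d=-b(x_2,x_3,x_4)\,b(y_2,y_3,y_4)\), where \(b(x,x',x'')=\tr((xx'-x'x)x'')\).
\end{lemma}
\begin{proof}
These are polynomial identities, so we may assume that \(d\) is invertible. Then \(x_i^*=d^{-1}\sum_jm_{ji}y_j\) is the basis dual to \((x_i)\) under the trace form. The first two formulas say that \(z=\sum\tr(zx_i^*)x_i\) and \(\sigma=\sum x_i\otimes x_i^*\). The second sum is independent of the basis, and can be evaluated on the elementary matrices.

The form \(b\) is alternating and vanishes if an argument is scalar. Evaluating it on \((E_{12},E_{21},E_{11})\) shows that it is, up to a fixed sign, the determinant of the four vectors \(1,x,x',x''\). The trace form has discriminant \(-1\), and the last formula follows.
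\end{proof}

By a \emph{level} we mean an open subgroup \(K\) of a principal congruence subgroup of \(\GL_2(\widehat\cO)\) of some level \(N\geq3\). Then \(Y_K\) is smooth and \(Y_\infty\to Y_K\) is a \(\Kbar\)-torsor. For a finite smooth \(A[\Kbar]\)-module \(M\) we have
\begin{equation}\label{HS}
R\Gamma(Y_K,M)=R\Gamma(\Kbar,\cH_s\otimes^L_AM).
\end{equation}
The manifold \(Y_K(\mathbb{C})\) has the homotopy type of a finite CW complex. Hence \(\cH_s\) is represented in \(D(\Kbar)\) by a bounded complex of finite direct sums of the injective module \(C^\infty(\Kbar,A)\). A rational prime \(q\neq\ell\) is \emph{good} for \((K,M)\) if \(K=K^q\times\GL_2(\cO\otimes\Z_q)\) and the second factor acts trivially on \(M\).

From now on, \(\pi\) denotes a cuspidal representation of parallel weight two unless we say otherwise. Frobenius elements are geometric, and \(\varepsilon\) is the cyclotomic character. We normalise the Hecke operator \(T_\fp\) so that it acts on the \(\pi\)-part of cohomology by \(\tr\rho_\pi(\Frob_\fp)\). We use the following known results.

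\begin{enumerate}
\item[(A)] The representation \(\rho_\pi\) is irreducible. At places above \(\ell\) it is de Rham, with the same Hodge--Tate weights as \(1\oplus\varepsilon^{-1}\) at each embedding. At every finite place, including those above \(\ell\), its Frobenius-semisimple Weil--Deligne representation corresponds to the local component of \(\pi\) \cite{Car,Tay,Ski}.
\item[(B)] The image of \(\varinjlim H^r_c(Y_K,\Qbar_\ell)\) in \(\varinjlim H^r(Y_K,\Qbar_\ell)\) is the direct sum of \(\bigoplus_\pi H_\pi\otimes\pi_f\) and of characters factoring through the determinant \cite{Har}. The semisimplification of the \(\Gamma_\Q\)-module \(H_\pi\) is that of \(\rho_\pi^\pl|_{\Gamma_\Q}\) \cite{BL}.
\item[(C)] Let \(p\) be good for \(K\) and split completely in \(F\), and choose a place of \(\Qbar\) above \(p\). There are commuting partial Frobenius operators \(\varphi_\fp\), for \(\fp\mid p\), on \(R\Gamma(Y_K,A)\). They come from endomorphisms of the special fibre which are compatible with change of level and with the group action away from \(p\). Their product is \(\Frob_p\). On \(H_\pi\), the operator \(\varphi_\fp\) is killed by the characteristic polynomial of \(\rho_\pi(\Frob_\fp)\). See \cite[Appendix A]{NekES} and \cite[\S4.6]{TX}.
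\item[(D)] Every subgroup of finite index in \(\cO^\times\) contains a congruence subgroup, whose modulus may be chosen prime to any given integer \cite{Che}.
\end{enumerate}

\begin{definition}
We call \(\pi\) \emph{regular} if the projective representations of \(\Gamma'\) attached to the \(\rho_\pi^v\), \(v\in\Sigma\), are pairwise non-isomorphic. Let \(\cP\) be the countable set of regular \(\pi\) for which \(\rho_\pi\) is not induced from a quadratic extension.
\end{definition}

Let \(\pi\in\cP\). By (A), the projective image of \(\rho_\pi\) is infinite and irreducible, and it is not dihedral, so it is Zariski dense in \(\PGL_2\). By Goursat's lemma the image of \(\Gamma'\) is Zariski dense in the connected group \(\PGL_2^\Sigma\). This has two consequences. First, the \(\gamma\in\Gamma'\) for which \(\bigotimes_v\rho_\pi^v(\gamma)\) has \(2^r\) distinct eigenvalues form a dense open subset of \(\Gamma'\). Second, \(\rho_\pi^\pl|_{\Gamma_\Q}\) is irreducible. By (B) and Schur's lemma, there is therefore a unique extension of the Galois action on \(H_\pi\) to an action of \(\Gpl\) isomorphic to \(\rho_\pi^\pl\). We give \(H_\pi\) this action for \(\pi\in\cP\).

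\section{Auxiliary primes}

Let \(q\neq\ell\) split completely in \(F\). Let \(I_q\subset\prod_{\fq\mid q}\GL_2(\cO_\fq)\) be the upper triangular Iwahori subgroup, and \(I_q^+\) its pro-\(q\) radical. Choose a generator \(\zeta\) of \(\FF_q^\times\), and let \(t_\fq\in I_q/I_q^+\) be \(\diag(\zeta,\zeta^{-1})\) in the factor \(\fq\). Consider the symmetric polynomials
\[ D=\prod_{i=1}^r(X_i-1),\qquad E=\prod_{i\neq j}(X_i-X_j)(X_iX_j-1),\qquad f=D^{2r+1}E, \]
and let \(D_q,E_q,f_q\) be their values at \((t_\fq)_{\fq\mid q}\).

\begin{proposition}\label{kill}
Let \(M\) be a finite smooth \(A[\Kbar]\)-module. Suppose that \(q\) is good for \((K,M)\) and that \(I_q^+\subset J\subset I_q\). Then \(D_q^r\) kills \(H^i(Y_{K^qJ},M)\) for \(i<r\), and kills \(H^i_c(Y_{K^qJ},M)\) for \(i>r\).
\end{proposition}
\begin{proof}
The second statement follows from the first by Poincar\'e duality.

We use the standard models \(\cY_0\to\cY\) over \(\Z_q\), of levels \(K^qI_q\) and \(K\), and the projective minimal compactification \(\cY^*\) of \(\cY\) \cite{Chai,Pap,Dia}. The scheme \(\cY\) is an \'etale quotient of a moduli space of abelian varieties \(B\) with real multiplication. The scheme \(\cY_0\) also records subgroups \(C_\fq\subset B[\fq]\) of order \(q\), and it is finite over \(\cY\) because \(q\) splits completely. In the geometric special fibre of \(\cY^*\), let \(U\) be the union of the ordinary locus and the cusps, and let \(Z\) be its complement. The set \(U\) is affine, since it is the non-vanishing locus of a power of the Hasse invariant, which is a section of an ample line bundle.

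Let \(h:Y_{K^qJ}\to Y_K\) be the covering map and \(j\) the inclusion of \(Y_K\) in its minimal compactification. Put \(\cF=R\Psi(Rj_*h_*M)\). The hypercohomology of \(\cF\) is \(H^*(Y_{K^qJ},M)\). The functor \(Rj_*\) is left exact and \(R\Psi\) is exact for the perverse \(t\)-structure \cite{BBD,Ill}. Artin vanishing, and d\'evissage to \(\FF_\ell\)-coefficients, then give \(H^i_c(U,\cF)=0\) for \(i<r\). So in these degrees \(H^i(Y_{K^qJ},M)\) injects into \(H^i(Z,\cF)\). The latter group has a filtration with at most \(r\) graded pieces, each a subquotient of some \(H^a(Z,\mathcal{H}^b\cF)\). It therefore suffices to show that \(D_q\) kills the stalks of \(\mathcal{H}^b\cF\) at closed points of \(Z\).

Such a stalk is a sum of stalks of nearby cycles at non-ordinary points \(y\) of \(\cY_0\). Let \(S\neq\emptyset\) be the set of \(\fq\) at which \(y\) is supersingular. By Serre--Tate theory, the completed strict local ring at \(y\) is the completed tensor product over \(\fq\mid q\) of local rings of the modular curve of level \(\Gamma_0(q)\). For \(\fq\notin S\) this factor is formally smooth. For \(\fq\in S\) it is \(W(\overline{\FF}_q)[[a_\fq,b_\fq]]/(a_\fq b_\fq-q)\), where \(a_\fq,b_\fq\) are Oort--Tate parameters of \(C_\fq\) up to units \cite{DR,Pap}.

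The cover \(Y_{K^qJ}\to Y_{K^qI_q}\) is Galois, with group a quotient \(\Theta\) of \(I_q/I_q^+\). It is induced from the torsor of generators of the groups \(C_\fq\) and \(B[\fq]/C_\fq\). The torsor of generators of \(C_\fq\) has local equation \(z^{q-1}=a_\fq\), and \(B[\fq]/C_\fq\) is locally the Cartier dual of \(C_\fq\). On the geometric Milnor fibre at \(y\), the cover is therefore tame. Its monodromy around the node indexed by \(\fq\in S\) is generated by \(t_\fq\), and the other \(\fq\) contribute nothing.

By the computation of nearby cycles at a node and the K\"unneth formula \cite[\S4]{Ill}, the stalk at \(y\) is
\[ H^b\Big(\prod_{\fq\in S}\widehat\Z^{(q)}(1),\,M\otimes\Z[\Theta]\Big), \]
where the factor \(\fq\) acts through a surjection onto the subgroup of \(\Theta\) generated by \(t_\fq\). An abelian group acts trivially on its own cohomology. So \(t_\fq-1\) kills the stalk for \(\fq\in S\), and hence so does \(D_q\).
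\end{proof}

\begin{lemma}\label{norm}
There is an integer \(n_0=n_0(r,s)\) such that, whenever \(\ell^{n_0}\mid m\), the norm element of \(A[(\Z/m)^r]\) is a multiple of the value of \(f\) at the standard generators.
\end{lemma}
\begin{proof}
The image of \(f\) in the domain \(\FF_\ell[[\Z_\ell^r]]\) is nonzero, so \(f\) is not a zero divisor in \(A[[\Z_\ell^r]]\). Dually, \(f\) is surjective on \(C^\infty(\Z_\ell^r,A)\). So the constant function \(1\) is \(f\) applied to a function on some \((\Z/\ell^{n_0})^r\). Pull this relation back to \((\Z/m)^r\), and identify functions with elements of the group ring.
\end{proof}

We also use the following observation.
\begin{equation}\label{cores}
\parbox{0.88\textwidth}{Let \(G\) be profinite, \(\Delta\) finite, and \(W\) a smooth \(G\times\Delta\)-module killed by the norm element of \(\Delta\). Then corestriction \(H^*(G,W)\to H^*(G\times\Delta,W)\) is zero.}
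\end{equation}
Indeed, it is obtained by applying \(R\Gamma(G,-)\) to the composite of the norm \(W\to W^\Delta\) and the map \(W^\Delta\to R\Gamma(\Delta,W)\).

Let \(\cQ_n\) be the infinite set of primes \(q\neq\ell\) which split completely in the field obtained from \(F'\) by adjoining all \(\ell^n\)-th roots of all units of \(F'\). In particular \(q\equiv1\bmod\ell^n\). For a finite set \(Q\subset\cQ_n\) of primes good for \(K\), let \(K_0(Q)\subset K\) have components \(I_q\) for \(q\in Q\). Let \(K_1(Q)\subset K_0(Q)\) be the subgroup where the lower right entry is an \(\ell^n\)-th power modulo each \(\fq\) above \(Q\). Every global unit in \(K\) lies in \(K_1(Q)\). So \(Y_{K_1(Q)}\to Y_{K_0(Q)}\) is Galois with group \(\Delta_Q=\prod_{q\in Q}\Delta_q\), where \(\Delta_q\simeq(\Z/\ell^n)^r\) is generated by the \(t_\fq\). We call \(Q\) an \emph{auxiliary set} for \((K,M)\) if \(n\geq n_0\) and \(Q\) consists of \(r+1\) primes of \(\cQ_n\) which are good for \((K,M)\).

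\begin{proposition}\label{efface}
Let \(M\) be a finite smooth \(A[\Kbar]\)-module and \(Q\) an auxiliary set for \((K,M)\). The pull-back \(H^i_c(Y_K,M)\to H^i_c(Y_{K_1(Q)},M)\) is zero for \(i>r\). For \(i=r\) its image lies in \(\sum_{q\in Q}f_qH^r_c(Y_{K_1(Q)},M)\).
\end{proposition}
\begin{proof}
Let \(M^\vee=\Hom(M,A)\) and \(C=R\Gamma(Y_{K_1(Q)},M^\vee)\in D(\Delta_Q)\). Let \(W\subset H^r(C)\) be the submodule killed by the Poincar\'e adjoints of all the \(f_q\). Let \(C'\to C\) be the truncation with the same cohomology as \(C\) below degree \(r\), with \(H^r(C')=W\), and with no higher cohomology. By Proposition \ref{kill} and Lemma \ref{norm}, the norm element of each \(\Delta_q\) kills \(H^*(C')\).

Write the corestriction from the trivial group to \(\Delta_Q\) as a composite of \(r+1\) corestrictions, adding one factor \(\Delta_q\) at a time. By \eqref{cores}, each of them takes a class coming from \(\tau^{\leq b}C'\) to a class coming from \(\tau^{\leq b-1}C'\). The composite \(H^*(C')\to H^*(\Delta_Q,C')\) is therefore zero. Hence the trace map to \(H^*(Y_{K_0(Q)},M^\vee)\) kills \(W\), and kills \(H^i(C)\) for \(i<r\). Poincar\'e duality gives the result.
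\end{proof}

\begin{corollary}\label{top}
We have \(H^i(\cH_s)=0\) for \(i>r\), and \(\Pi_s=\varinjlim_KH^r_c(Y_K,A)\).
\end{corollary}
\begin{proof}
Each component of the Borel--Serre boundary of \(Y_K\) is the classifying space of an extension of a free abelian group of units by a lattice in \(F\). By (D), both groups become arbitrarily divisible as \(K\) shrinks. So the boundary cohomology vanishes in the limit in positive degrees. Thus \(\varinjlim H^i_c(Y_K,A)=H^i(\cH_s)\) for \(i\geq2\), and we apply Proposition \ref{efface}.
\end{proof}

The next proposition lifts torsion classes to regular cusp forms.

\begin{proposition}\label{lift}
Let \(L\) be a smooth \(\Kbar\)-module which is free of finite rank over \(\Z_\ell\), with an equivariant surjection \(L\to A\) onto the trivial module. Let \(Q\) be an auxiliary set for \((K,L)\), and put \(K'=K_1(Q)\). For each \(x\in H^r_c(Y_K,A)\) there is \(y\in H^r(Y_{K'},L)\) such that:
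\begin{enumerate}
\item \(x\) and \(y\) have the same image in \(H^r(Y_{K'},A)\);
\item \(uy=0\) for every \(\Z_\ell[\Delta_Q]\)-linear endomorphism \(u\) of \(H^r(Y_{K'},L)\) which vanishes on the summands \(H_\pi\otimes(\pi_f\otimes L)^{K'}\) of \(H^r(Y_{K'},L)\otimes\Qbar_\ell\) with \(\pi\) regular.
\end{enumerate}
\end{proposition}
\begin{proof}
By passage to the limit, Proposition \ref{kill} also holds for coefficients in a lattice, or in a lattice tensored with \(\Q_\ell/\Z_\ell\). By Proposition \ref{efface}, the pull-back of \(x\) is \(\sum_qD_q^{2r+1}E_qx_q\) with \(x_q\in H^r_c(Y_{K'},A)\). The obstruction to lifting \(x_q\) to \(L\) lies in \(H_c^{r+1}(Y_{K'},\ker(L\to A))\), which is killed by \(D_q^r\). So \(D_q^rx_q\) lifts to \(H^r_c(Y_{K'},L)\). Let \(y_q\) be the image of such a lift in \(H^r(Y_{K'},L)\), and put \(y=\sum_qD_q^{r+1}E_qy_q\). This satisfies (1).

The element \(D_q\) kills characters which factor through the determinant. We claim that \(E_q\) kills the part of level \(K'\) of any \(\pi\) which is not regular. Take an eigenvector for \(\Delta_q\) on which \(t_\fq\) has eigenvalue \(\zeta_\fq\). Let \(\tau\in\Gamma'\) be an inertia element above \(q\) on which the mod \(q\) cyclotomic character has value \(\zeta\). By (A), the ratio of the eigenvalues of \(\rho_\pi^v(\tau)\) is \(\zeta_\fq^{\pm1}\), where \(\fq\) is the prime corresponding to \(v\). If \(\pi\) is not regular, it follows that \(\zeta_\fq=\zeta_{\fq'}^{\pm1}\) for some \(\fq\neq\fq'\). This proves the claim.

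By (B), the class \(uD_qE_qy_q\) is therefore torsion. Torsion classes come from \(H^{r-1}(Y_{K'},L\otimes\Q_\ell/\Z_\ell)\), so they are killed by \(D_q^r\). Hence \(uy=0\).
\end{proof}

\section{Rigidity}

In this section we fix \(s\), and write \(\cH=\cH_s\) and \(\Pi=\Pi_s\).

\begin{definition}
A smooth \(A[\cG]\)-module \(W\) is \emph{negligible} if \(D_q^r\) kills \(W^{I_q^+}\) for every prime \(q\neq\ell\) which splits completely in \(F\).
\end{definition}

By Proposition \ref{kill}, \(H^i(\cH)\) is negligible for \(i<r\). If \(W\) is negligible, then so is \(C^\infty(S,W)\) for any profinite set \(S\).

\begin{proposition}\label{orth}
If \(W\) is negligible, then \(R\Hom_\cG(\cH,W)=0\), and \(R\Hom_{\Kbar}(\cH,W)=0\) for every level \(K\).
\end{proposition}
\begin{proof}
We begin with \(\Kbar\). It suffices to treat \(C^\infty(\Kbar,A)\) in place of \(\cH\). This module is the union of the modules of functions on its finite quotients, so
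\[ R\Hom_{\Kbar}(C^\infty(\Kbar,A),W)=R\varprojlim_{K'\subset K}R\Gamma(\Kbar',W), \]
where the transition maps are corestrictions. It is thus enough to find, inside any level \(K\), an open subgroup from which corestriction vanishes.

Choose \(q\equiv1\bmod\ell^{n_0}\) which is good for \(K\) and splits completely in \(F\). By (D) we can shrink \(K^q\) so that all global units in \(K\) are \(\equiv1\bmod q\). Put \(K'=K^qI_q\) and \(K''=K^qI_q^+\), and let \(P\) be the image of \(I_q^+\) in \(\cG\). Then \(P\) is a normal pro-\(q\) subgroup of \(\Kbar'\), and
\[ \Kbar'/P=(\Kbar''/P)\times(I_q/I_q^+). \]
By Lemma \ref{norm}, the norm element of \(I_q/I_q^+\) is a multiple of \(D_q^r\), so it kills \(W^P\). By \eqref{cores}, corestriction from \(\Kbar''\) to \(\Kbar'\) is zero.

For \(\cG\), resolve the trivial module by the permutation modules \(A[(\cG/\Kbar)^{a+1}]\), \(a\geq0\). Each is a direct sum of modules \(A[\cG/\Kbar']\) with \(K'\subset K\) open, and
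\[ R\Hom_\cG(A[\cG/\Kbar']\otimes\cH,W)=R\Hom_{\Kbar'}(\cH,W)=0 . \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
The first assertion is part of Corollary \ref{top}. The functor \(C^\infty(\Gamma,-)\) is exact, and is right adjoint to restriction from \(\cG\times\Gamma\) to \(\cG\). For \(X\in D^b(\cG\times\Gamma)\) and a smooth \(\cG\times\Gamma\)-module \(W\), the standard resolution of \(W\) therefore gives a spectral sequence
\begin{equation}\label{ss}
E_1^{a,b}=\Hom_{D(\cG)}(X,C^\infty(\Gamma^a,W)[b])\ \Longrightarrow\ \Hom_{D(\cG\times\Gamma)}(X,W[a+b]).
\end{equation}

(1) By \eqref{ss} and Proposition \ref{orth}, there are no nonzero maps from \(X\) to shifts of modules which are negligible over \(\cG\). The same then holds for maps to shifts of \(\tau^{<r}X'\). Hence \(\Hom(X,X'[i])=\Hom(X,H^r(X')[i-r])\). The claim follows because \(X\) has no cohomology above degree \(r\).

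(2) We construct lifts \(X_j\) of \(\tau^{\geq j}\cH\) by descending induction, starting from \(X_r=\Pi[-r]\). Suppose that \(X=X_{j+1}\) has been constructed, with \(0\leq j<r\), and put \(N=H^j(\cH)\). The object \(\tau^{\geq j}\cH\) is the fibre of a map \(\kappa:X\to N[1-j]\) in \(D(\cG)\). For negligible \(W\), Proposition \ref{orth} gives
\[ \Hom_{D(\cG)}(X,W[b])=\Hom_{D(\cG)}(\tau^{\leq j}\cH,W[b-1]). \]
This group vanishes for \(b<1-j\). For \(b=1-j\) it is identified with \(\Hom_\cG(N,W)\) by composition with \(\kappa\).

Each \(\gamma\in\Gamma\) acts on \(X\) by an automorphism in \(D(\cG)\). So there is a unique \(\cG\)-endomorphism \(\gamma\) of \(N\) with \(\gamma\kappa=\kappa\gamma\), and by uniqueness this defines an action of \(\Gamma\) on \(N\). To see that it is smooth, consider the map \(X\to C^\infty(\Gamma,N)[1-j]\) adjoint to \(\kappa\). Its target is negligible, so in \(D(\cG)\) it corresponds to a homomorphism \(N\to C^\infty(\Gamma,N)\). Evaluating this homomorphism at \(\gamma\) gives the action of \(\gamma\), as required.

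Now take \(W=N\) in \eqref{ss}. The rows with \(b<1-j\) vanish, and \(\kappa\in E_1^{0,1-j}\). The element \(d_1\kappa\) lies in \(\Hom_\cG(N,C^\infty(\Gamma,N))\). It is zero, because its value at each \(\gamma\) is zero by the relation \(\gamma\kappa=\kappa\gamma\). So \(\kappa\) lifts to a map in \(D(\cG\times\Gamma)\), and we let \(X_j\) be its fibre. The object \(X_0\) is the required lift.
\end{proof}

Since \(\Pi_s\) is the top cohomology of \(\cH_s\), we have \(\Pi_{s+1}/\ell^s=\Pi_s\).

\begin{definition}
We put \(\cE=\varprojlim_s\End_\cG(\Pi_s)=\varprojlim_s\End_{D(\cG)}(\cH_s)\), with the topology of pointwise convergence on the discrete modules \(\Pi_s\).
\end{definition}

By \eqref{HS}, the ring \(\cE\) acts on \(H^i(Y_K,M)\) for finite \(M\), and hence on \(H^i(Y_K,L)\) for finitely generated \(\Z_\ell\)-modules \(L\). These actions commute with Hecke correspondences and with maps of coefficients. In particular \(\cE\) acts on each \(H_\pi\). The Galois action gives a continuous homomorphism \(\Gamma_\Q\to\cE^\times\).

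\begin{lemma}\label{compact}
The ring \(\cE\) is compact, and its actions on the groups \(H^i(Y_K,M)\) are continuous.
\end{lemma}
\begin{proof}
The argument for Theorem \ref{rigid}(1) also gives \(\End_{\Kbar}(\Pi_s)=\End_{D(\Kbar)}(\cH_s)\). Represent \(\cH_s\) by a bounded complex of finite sums of \(C^\infty(\Kbar,A)\). Its endomorphisms and homotopies are given by matrices over the profinite ring \(A[[\Kbar]]\). By compactness,
\begin{equation}\label{prof}
\End_{\Kbar}(\Pi_s)=\varprojlim_{K'}\End_{D(\Kbar/\Kbar')}(R\Gamma(Y_{K'},A)),
\end{equation}
where \(K'\) runs over the open normal subgroups of \(K\). This is a limit of finite rings. It acts continuously on \(H^i(Y_K,M)\), and continuously and faithfully on \(\Pi_s\). So its profinite topology is that of pointwise convergence, and \(\End_\cG(\Pi_s)\) is a closed subring.
\end{proof}

\section{Partial Frobenius elements}

Fix a non-principal ultrafilter on \(\mathbb{N}\). For \(\gamma\in\Gamma_F\), use Chebotarev's theorem to choose Frobenius elements \(\Frob_{\fp_j}\to\gamma\), at primes of distinct residue characteristics. For any given level, \(T_{\fp_j}\) is defined for all large \(j\). Taking the limit along the ultrafilter in each finite ring of \eqref{prof}, we obtain an endomorphism of each \(\Pi_s\). It commutes with \(\cG\), so we get an element \(T(\gamma)\in\cE\). It acts on \(H_\pi\) by \(\tr\rho_\pi(\gamma)\).

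The same limits define operators \(T(\gamma)\) on the finite groups \(H^i_c(Y_K,M)\). Let \(\TT\) be the polynomial ring over \(\Z_\ell\) in the symbols \(T(\gamma)\), \(\gamma\in\Gamma_F\). It maps to \(\cE\). It acts on cohomology with and without supports, compatibly with pull-backs, maps of coefficients and the map \(H^i_c\to H^i\).

\begin{theorem}\label{dense}
The map \(\cE\to\prod_{\pi\in\cP}\End(H_\pi)\) is injective. It is therefore a homeomorphism onto a closed subring.
\end{theorem}
\begin{proof}
Fix a prime \(\fl\mid\ell\) of \(F\). We say that \(\pi\) has \emph{type (a)} if \(\pi_\fl\) is supercuspidal. We say that it has \emph{type (b)} if \(\pi_\fl\) is a subquotient of the principal series of \((\chi_1,\chi_2)\) with \(\chi_1^2\neq\chi_2^2\). We first prove the following claim, for either one of the two types:
\begin{quote}
\emph{If \(u\in\cE\) kills \(H_\pi\) for all regular \(\pi\) of that type, then \(u=0\).}
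\end{quote}
The device of realising a torsion module as a quotient of a lattice of types is taken from \cite{Sch,EP,FS}.

For type (a), choose \(\beta\in M_2(\cO_\fl)\) whose characteristic polynomial is irreducible modulo \(\fl\). For type (b), take \(\beta=\diag(1,0)\). Let \(x\in\Pi_s\). For \(a\) large, put \(J=1+\fl^aM_2(\cO_\fl)\), choose a surjective additive map \(\theta:\fl^a/\fl^{2a}\to\Z/\ell^s\), and define a surjective homomorphism
\[ \lambda:J\to\Z/\ell^s,\qquad\lambda(1+y)=\theta(\tr\beta y). \]
We take \(a\) so large that \(1+\fl^a\cO_\fl\) consists of squares. By Corollary \ref{top} and (D), we may also assume that \(x\) comes from \(H^r_c(Y_K,A)\) for a level \(K=J\times K^\fl\) in which every global unit lies in \(\ker\lambda\). Let \(L\) be the quotient of the group ring \(\Z_\ell[\Z/\ell^s]\) by its norm element, with \(\Kbar\) acting through \(\lambda\). The augmentation gives a surjection \(L\to A\), and \(L\otimes\Qbar_\ell\) is the sum of the nontrivial characters of \(\Z/\ell^s\).

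Suppose that \((\pi_f\otimes L)^J\neq0\), so that \(\pi_\fl\) contains a nontrivial character of \(J\) factoring through \(\lambda\). Restrict this character to the last subgroup \(1+\fl^bM_2(\cO_\fl)\) on which it is nontrivial. We find that \(\pi_\fl\) contains the stratum of level \(b\geq a\) attached to a scalar multiple of \(\beta\). In case (a) this stratum is simple, so \(\pi_\fl\) is supercuspidal \cite[13.3, 14.5]{BH}. In case (b) it is split fundamental, so \(\pi_\fl\) occurs in a principal series with \(\chi_1/\chi_2\) nontrivial on \(1+\fl^b\cO_\fl\) \cite[14.2]{BH}. In both cases \(\pi\) has the chosen type. Proposition \ref{lift} now gives \(ux=0\), and the claim follows.

Now suppose that \(u\) kills \(H_\pi\) for all \(\pi\in\cP\). Let \(\Gamma_\fl\subset\Gamma_F\) be a decomposition group at \(\fl\), and let \(\kappa\) be the commutator of two of its elements. Let \(\pi\) be regular of type (b) but not in \(\cP\), so that \(\rho_\pi\) is induced from a quadratic extension. The prime \(\fl\) splits in that extension, because \(\pi_\fl\) is not isomorphic to a nontrivial quadratic twist of itself. So \(\rho_\pi(\kappa)=1\). Thus \(u\,(T(\kappa)-2)\) kills \(H_\pi\) for every regular \(\pi\) of type (b), and it is zero by the claim.

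If \(\pi\) has type (a), then \(\rho_\pi|_{\Gamma_\fl}\) is irreducible by (A). An irreducible subgroup of \(\GL_2(\Qbar_\ell)\) contains two elements with no common eigenvector, and their commutator has trace different from \(2\). Hence \(u\) kills \(H_\pi\). The claim for type (a) gives \(u=0\). The last assertion of the theorem follows from Lemma \ref{compact}.
\end{proof}

We say that \(g\in\Gpl\) \emph{lies in} \(\cE\) if some element of \(\cE\), necessarily unique, acts as \(g\) on \(H_\pi\) for every \(\pi\in\cP\). The elements of \(\Gamma_\Q\) lie in \(\cE\).

\begin{proposition}\label{open}
For every \(x\in\Gamma'\) and \(v\in\Sigma\), the element \(x_{[v]}\) lies in \(\cE\).
\end{proposition}
\begin{proof}
By Baire's theorem, there is a dense set of \(\gamma\in\Gamma'\) which have \(2^r\) distinct eigenvalues on \(H_\pi\) for every \(\pi\in\cP\). Fix such a \(\gamma\). Choose Frobenius elements \(\gamma_j\to\gamma\) at places above distinct primes \(p_j\) which split completely in \(F'\). The chosen place identifies the primes of \(F\) above \(p_j\) with \(\Sigma\), and \(\iota_v^{-1}\gamma_j\iota_v\) is a Frobenius element at the prime labelled \(v\).

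As above, the limits of the partial Frobenius operators in (C) are elements \(\varphi_v\in\cE\). They commute, and their product is \(\gamma\). On \(H_\pi\), the operator \(\varphi_v\) is killed by the characteristic polynomial of \(\rho_\pi^v(\gamma)\), whose roots we call \(\alpha_{v,+}\) and \(\alpha_{v,-}\).

The \(\varphi_v\) preserve each eigenline of \(\gamma\) in \(H_\pi\). On the line with eigenvalue \(\prod_v\alpha_{v,e_v}\), each \(\varphi_v\) acts by one of the \(\alpha_{v,\pm}\), and the product of these scalars is \(\prod_v\alpha_{v,e_v}\). As the \(2^r\) products are distinct, \(\varphi_v\) acts by \(\alpha_{v,e_v}\). So \(\varphi_v\) acts as \((\iota_v^{-1}\gamma\iota_v)_{[v]}\). This proves the proposition for a dense set of \(x\). It follows for all \(x\), because the image of \(\cE\) is closed.
\end{proof}

If \(r=2\), then \(F'=F\), and \(\Gpl\) is generated by \(\Gamma_\Q\) and \(\Gamma_F^\Sigma\). In that case we have shown that all of \(\Gpl\) lies in \(\cE\).

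\section{Units and the reducible locus}

In this section \(r\geq3\). Let \(\fa\subset\TT\) be the ideal generated by the determinants \(\det(T(x_iy_j))_{1\leq i,j\leq4}\) with \(x_i,y_j\in\Gamma'\). It vanishes at \(\pi\) exactly when \(\rho_\pi|_{\Gamma'}\) is reducible. We will find two elements of \(\fa\) which behave like a regular sequence.

Let \(K\) be a level, and let \(\fq_1,\fq_2\) be degree one primes of \(F\) above distinct good primes \(q_1,q_2\equiv1\bmod\ell^n\). Let \(K_0\subset K\) be the subgroup which is upper triangular modulo \(\fq_1\fq_2\). Taking the ratio of the diagonal entries modulo \(\fq_i\), and modulo \(\ell^n\)-th powers, gives a surjection
\[ \Kbar_0\to\Delta_1\times\Delta_2,\qquad\Delta_i\simeq\Z/\ell^n . \]
Let \(K^\sharp\subset K_0\) be the kernel of the induced map on \(K_0\). A generator \(\zeta_i\) of \(\FF_{q_i}^\times\) gives a generator \(\delta_i\) of \(\Delta_i\).

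\begin{proposition}\label{units}
Given \(K\) and \(s\), there is an integer \(k\geq1\) with the following property. For every \(n\) we can choose \(\fq_i\) and \(\zeta_i\) as above so that, for every finite set \(Q\subset\cQ_n\) of primes good for \(K^\sharp\), there are \(h_1,h_2\in\fa\) and \(c_1,c_2\in\TT\) with
\[ h_i+\ell^sc_i=(\delta_i+\delta_i^{-1}-2)^k\qquad(i=1,2) \]
as operators on the cuspidal part of \(H^r(Y_{K^\sharp_1(Q)},\Qbar_\ell)\).
\end{proposition}
\begin{proof}
\emph{Step 1: the units and the primes.} Let \(U\) be the group of totally positive units of \(F'\), and let \(G=\Gal(F'/F)\). By Dirichlet's theorem, \(\Hom(U,\Q)\) is the quotient of \(\Q[\Gal(F'/\Q)]\) by the trivial representation. As a \(G\)-module it therefore contains \(\Q[G]^{r-1}\). Since \(r\geq3\), there are \(\lambda_1,\lambda_2\in\Hom(U,\Z)\) whose \(2|G|\) translates are linearly independent. So there are \(u_1,u_2\in U\) such that, for \(h\in G\), we have \(\lambda_i(hu_j)\neq0\) exactly when \(i=j\) and \(h=1\).

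By Kummer theory, the Galois group of \(F'(\mu_{\ell^\infty},U^{1/\ell^\infty})\) over \(F'(\mu_{\ell^\infty})\) is open in \(\Hom(U,\Z_\ell(1))\) \cite{Rib}. Fix a basis of \(\Z_\ell(1)\), and multiply the \(\lambda_i\) by an integer so that they lie in this subgroup. For any \(n\), Chebotarev's theorem gives primes \(w_i\) of \(F'\) whose Frobenius in \(F'(\mu_{\ell^n},U^{1/\ell^n})\) is \(\lambda_i\). We take them above distinct good primes \(q_i\) which split completely in \(F'\). Then \(q_i\equiv1\bmod\ell^n\), and there is a generator \(\zeta_i\) of \(\FF_{q_i}^\times\) such that every \(u\in U\) is congruent modulo \(w_i\) to \(\zeta_i^{\lambda_i(u)}\) times an \(\ell^n\)-th power. Put \(\fq_i=w_i\cap F\).

With these choices, \(u_j\) is an \(\ell^n\)-th power modulo every prime of \(F'\) above \(\fq_1\), \(\fq_2\) or \(Q\), with the possible exception of \(w_j\).

\emph{Step 2: ramification at the remaining primes.} Put \(K'=K_1^\sharp(Q)\). Let \(\cB\) be the image of \(\TT[\Gamma']\) in \(\prod_\pi M_2(\Qbar_\ell)\) under the \(\rho_\pi\), where \(\pi\) runs over the finitely many representations with \(\pi_f^{K'}\neq0\). Let \(\TT'\subset\cB\) be the image of \(\TT\). Both rings are finite over \(\Z_\ell\), and the trace maps \(\cB\) to \(\TT'\).

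Let \(S\) be the set of places of \(F'\) above \(\ell\) or above primes which are not good for \(K\). We claim that each \(w\in S\) has a subgroup \(N_w\) of its inertia group, depending only on \(K\), such that:
\begin{itemize}
\item \(N_w\) has open image in the inertia subgroup of \(\Gal(F'^{\,ab}_w/F'_w)\);
\item \((g-1)^3\in\ell\cB\) for all \(g\in N_w\).
\end{itemize}
The levels \(K'\) and \(K\) agree at the primes below \(S\), so only finitely many inertial types occur there. By (A), there is a finite extension \(L_w/F'_w\), depending only on \(K\), over which all these \(\rho_\pi\) become semistable. If \(w\nmid\ell\), we take \(N_w\) to be the inertia group of \(L_w\); then \((g-1)^2=0\).

Suppose that \(w\mid\ell\). Let \(\cB_1\) be the projection of \(\cB\) to the factors which are crystalline over \(L_w\), and \(\cB_2\) its projection to the other factors. In the other factors \(\rho_\pi\) is reducible over \(L_w\), with inertial characters \(1\) and \(\varepsilon^{-1}\). So \((g-1)(g-\varepsilon(g)^{-1})=0\) in \(\cB_2\) for \(g\) in the inertia group of \(L_w\).

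Under left multiplication, the dual of \(\cB_1\otimes\Q_\ell\) is crystalline with Hodge--Tate weights \(0\) and \(1\). It therefore comes from an \(\ell\)-divisible group \cite[Theorem 0.3]{Kis}. By schematic closure, the dual of \(\cB_1/\ell\) extends to a finite flat group scheme. By Fontaine's bound \cite{Fon}, there is an upper numbering ramification group \(N_w\) of \(L_w\), of positive index depending only on \(L_w\), which acts trivially on \(\cB_1/\ell\). The first condition holds by local class field theory. For \(g\in N_w\), choose \(b\in\cB\) with \(g-1=\ell b\) in \(\cB_1\). Then
\[ (g-1-\ell b)(g-1)(g-\varepsilon(g)^{-1})=0\quad\text{in }\cB. \]
Since \(g\) is wild, \(\varepsilon(g)\equiv1\bmod\ell\), and the claim follows.

We replace the \(u_j\) by powers, depending only on \(K\), so that their local symbols at each \(w\in S\) lie in the image of \(N_w\).

\emph{Step 3: reciprocity.} Fix \(j\in\{1,2\}\), and put \(m=\lambda_j(u_j)\). Let \(\fc\subset\cB\) be the two-sided ideal generated by the additive commutators, and let \(\overline\cB=\cB/(\fc+\ell\cB)\). This is a finite commutative \(\FF_\ell\)-algebra, and the map \(\Gamma'\to\overline\cB^\times\) is continuous.

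Let \(\tau\) be an inertia element at \(w_j\) corresponding to \(\zeta_j\) under local class field theory. By (A), on a \(\delta_j\)-eigenvector of level \(K'\) with eigenvalue \(\xi\), the matrix \(\rho_\pi(\tau)\) has eigenvalues \(\xi\) and \(\xi^{-1}\). Hence \(T(\tau)\) acts as \(\delta_j+\delta_j^{-1}\) on cusp forms of level \(K'\), and \((\tau-1)^2=(T(\tau)-2)\tau\) in \(\cB\). As \(\xi\) has \(\ell\)-power order, \(T(\tau)-2\) is nilpotent in \(\overline\cB\), and so \(\tau\) is unipotent in \(\overline\cB\).

Again by (A), an inertia element above \(\fq_1\), \(\fq_2\) or \(Q\) which corresponds to an \(\ell^n\)-th power in the residue field is unipotent in every \(\rho_\pi\). The global reciprocity law for the totally positive unit \(u_j\) now gives a relation
\[ \tau^m\prod_\nu g_\nu=1\quad\text{in }\overline\cB,\qquad\text{where }(g_\nu-1)^3=0\text{ for each }\nu. \]
Each \(g_\nu\) satisfies \(g_\nu^{\ell^2}=1\), so \(\tau^{m\ell^2}=1\). Let \(e\) be the largest power of \(\ell\) dividing \(m\ell^2\). Since \(\tau\) is unipotent, \((\tau-1)^e=0\) in \(\overline\cB\). Hence \((T(\tau)-2)^e(\tau-1)\in\fc+\ell\cB\). Taking traces, we obtain
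\[ (T(\tau)-2)^{e+1}\in\tr(\fc)+\ell\TT'. \]
The ideal \(\tr(\fc)\) of \(\TT'\) is generated by the elements \(b(x,x',x'')\) with \(x,x',x''\in\Gamma'\). By Lemma \ref{gram}, its square lies in the image of \(\fa\). So \((T(\tau)-2)^k\in\fa\TT'+\ell^s\TT'\) for every \(k\geq(e+1)(s+1)\). This bound does not depend on \(n\) or \(Q\), and the proposition follows.
\end{proof}

\section{The plectic action}

\begin{theorem}\label{all}
Every element of \(\Gpl\) lies in \(\cE\).
\end{theorem}
\begin{proof}
We may assume that \(r\geq3\), and that \(g\) is either \(z_{[v]}\) with \(z\in\Gamma_F\) or a transposition \(\sigma_{vw}\). By Lemma \ref{gram} and Proposition \ref{open}, for each \(a\in\fa\) there is an element \([ag]\in\cE\) which acts as \(a\cdot g\) on every \(H_\pi\), \(\pi\in\cP\). By Theorem \ref{dense} it is unique and additive in \(a\), and
\begin{equation}\label{sym}
[ag]\,a'=[a'g]\,a\qquad(a,a'\in\fa).
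\end{equation}
We will prove, for every \(s\), that:
\begin{enumerate}
\item[(i)] \(\Pi_s=\fa\Pi_s\);
\item[(ii)] if \(\sum_ia_ix_i=0\) with \(a_i\in\fa\) and \(x_i\in\Pi_s\), then \(\sum_i[a_ig]x_i=0\).
\end{enumerate}
Granting this, the rule \(\sum a_ix_i\mapsto\sum[a_ig]x_i\) defines \(\cG\)-endomorphisms of the \(\Pi_s\) which are compatible as \(s\) varies. This gives \(\hat g\in\cE\) with \(\hat ga=[ag]\) for all \(a\in\fa\). For each \(\pi\in\cP\), some \(a\in\fa\) acts on \(H_\pi\) by a nonzero scalar, because \(\rho_\pi|_{\Gamma'}\) is irreducible. So \(\hat g\) acts as \(g\) on \(H_\pi\), as required.

We prove (ii), and obtain (i) along the way. By Corollary \ref{top}, we may suppose that the \(x_i\) lie in \(H^r_c(Y_K,A)\) and satisfy \(\sum a_ix_i=0\) there. Take \(k\) from Proposition \ref{units}, and put \(p(X)=(X+X^{-1}-2)^k\). Let \(X\) act on \(C^\infty(\Z_\ell,A)\) by translation by \(1\). Let \(R\) and \(P\) be the kernels of \((X-1)^{2k}\) and \((X-1)^{2k+1}\). The operator \(X-1\) is surjective, and its kernel consists of the constants. So \(R\) and \(P\) are finite free \(A\)-modules, and there is an exact sequence
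\begin{equation}\label{seq}
0\to R\to P\xrightarrow{\ p(X)\ }A\to0 .
\end{equation}
Choose \(n\geq n_0\) so that all the functions in \(P\) factor through \(\Z/\ell^n\), and then choose \(\fq_1,\fq_2\) as in Proposition \ref{units}. Letting \(X\) correspond to \(\delta_j\), we get two copies \(R_j\subset P_j\) of \(R\subset P\). They are \(\Kbar_0\)-submodules of the module of \(A\)-valued functions on \(\Delta_j\). Choose disjoint sets \(Q',Q'',Q'''\subset\cQ_n\), each consisting of \(r+1\) primes good for \(K^\sharp\).

Pull the \(x_i\) back to level \(K_0\). The obstruction to lifting them through the first copy of \eqref{seq} lies in \(H^{r+1}_c(Y_{K_0},R_1)\). By Proposition \ref{efface}, it vanishes after adding level at \(Q'\). We obtain classes \(z_i\in H^r_c(P_1)\) lifting the \(x_i\). The class \(\sum a_iz_i\) maps to zero in \(H^r_c(A)\), so it comes from a class in \(H^r_c(R_1)\). After adding level at \(Q''\), Proposition \ref{efface} lets us lift that class through
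\[ 0\to R_1\otimes R_2\to R_1\otimes P_2\to R_1\to0 \]
to a class \(y\in H^r_c(R_1\otimes P_2)\).

Now embed all these coefficient modules in the module of functions on \(\Delta_1\times\Delta_2\). By Shapiro's lemma we obtain classes \(z_i,y\in H^r_c(Y_{K_1^\sharp(Q'\cup Q'')},A)\) with
\[ p(\delta_1)z_i=x_i,\qquad p(\delta_2)y=\sum_ia_iz_i,\qquad p(\delta_1)y=0 . \]
Take \(h_j\) and \(c_j\) from Proposition \ref{units} for \(Q=Q'\cup Q''\cup Q'''\). Apply Proposition \ref{lift} with \(L=\Z_\ell\), the auxiliary set \(Q'''\), and the operator \(u=h_j+\ell^sc_j-p(\delta_j)\). It shows that \(h_j\) and \(p(\delta_j)\) agree on the images of \(z_i\) and \(y\) in \(\Pi_s\). So in \(\Pi_s\) we have
\[ h_1z_i=x_i,\qquad h_2y=\sum_ia_iz_i,\qquad h_1y=0 . \]
The construction of \(z_i\) did not use the relation among the \(x_i\), so the first equation proves (i). Finally, by \eqref{sym},
\[ \sum_i[a_ig]x_i=\sum_i[a_ig]h_1z_i=[h_1g]\sum_ia_iz_i=[h_1g]h_2y=[h_2g]h_1y=0 . \]
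This proves (ii).
\end{proof}

By Theorems \ref{all} and \ref{dense}, we have a continuous homomorphism \(\Gpl\to\cE^\times\) extending the Galois action. In other words, \(\Gpl\) acts smoothly and compatibly on the \(\Pi_s\), commuting with \(\cG\). By Theorem \ref{dense}, any identity between elements of \(\Gpl\) and of \(\TT\) which holds in \(\rho_\pi^\pl\) for all \(\pi\in\cP\) holds in \(\cE\). It then holds on cohomology in every degree and with all coefficients. In particular \(\TT\) commutes with \(\Gpl\).

\begin{proof}[Proof of Corollary \ref{eigen}]
(i) Let \(H[\rho]\) be the eigenspace. By continuity, \(T(\gamma)\) acts on it by \(\tr\rho(\gamma)\). Choose \(x_i=y_i\in\Gamma_F\), for \(1\leq i\leq4\), so that the \(\rho(x_i)\) form a basis of \(M_2(k)\). The two identities of Lemma \ref{gram}, with \(T\) in place of the trace, hold in \(\cE\) for the elements \(z_{[v]}\) and \(\sigma_{vw}\). The factor \(d\) acts on \(H[\rho]\) by a nonzero scalar.

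The first identity shows that each copy of \(k[\Gamma_F]\) acts on \(H[\rho]\) through \(\rho\). So \(H[\rho]\) is a module over the matrix algebra \(M_2(k)^{\otimes\Sigma}\). The second identity shows that \(\sigma_{vw}\) acts as the element of this algebra which flips the factors \(v\) and \(w\). Hence \(H[\rho]\) is a sum of copies of \(\rho^\pl\).

(ii) The space \(H^0(Y_\infty,\Z_\ell)\otimes\Qbar_\ell\), where we take the direct limit over finite levels, is a sum of distinct characters of \(\cG\). By class field theory these are indexed by the finite order characters \(\chi\) of \(\Gamma_F\), in such a way that \(T(z)\) acts on the line indexed by \(\chi\) as \(\chi(z)(1+\varepsilon(z)^{-1})\). The group \(\Gpl\) acts on this line by a character, so \(z_{[v]}\) acts by a scalar \(\theta(z)\) independent of \(v\). Put \(S(z)=T(z)^2-T(z^2)\), which acts on \(H_\pi\) by \(2\det\rho_\pi(z)\). In \(\cE\) we have
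\[ 2z_{[v]}^2-2T(z)z_{[v]}+S(z)=0,\qquad(2z_{[v]}z_{[w]}-S(z))(1-\sigma_{vw})=0 . \]
The first identity shows that \(\theta(z)\) is \(\chi(z)\) or \(\chi(z)\varepsilon(z)^{-1}\) for each \(z\). A group is not the union of two proper subgroups, so \(\theta=\chi\) or \(\theta=\chi\varepsilon^{-1}\). Since \(\Gamma_\Q\) acts on the line through a finite quotient, \(\theta=\chi\). The second identity then shows that \(\sigma_{vw}\) acts trivially.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{finite}]
By Theorem \ref{rigid}(2), the action of \(\Gpl\) on \(\Pi_s\) comes from a lift \(\cH_s^\pl\). Its restriction to \(\cG\times\Gamma_\Q\) and the complex \(\cH_s\) are two lifts with the same action of \(\Gamma_\Q\) on \(\Pi_s\). By Theorem \ref{rigid}(1), there is a unique isomorphism between them which is the identity on \(\Pi_s\). The same argument identifies \(\cH^\pl_{s+1}\otimes^L\Z/\ell^s\) with \(\cH_s^\pl\), and shows that the two identifications are compatible. The resulting action on cohomology is the one given by \(\Gpl\to\cE^\times\). So Corollary \ref{eigen}(i), whose proof used only that action, shows that \(H_\pi\simeq\rho_\pi^\pl\) for every \(\pi\).

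Any other system as in the theorem gives a second homomorphism \(\Gpl\to\cE^\times\). By the last paragraph of \S2, the two homomorphisms agree on \(H_\pi\) for \(\pi\in\cP\). They are therefore equal, by Theorem \ref{dense}. By Theorem \ref{rigid}(1), the two systems are uniquely isomorphic.

For Corollary \ref{finite}, formula \eqref{HS} shows that \(R\Gamma(\Kbar,\cH_s^\pl\otimes^L_AL/\ell^s)\) lifts \(R\Gamma(Y_K,L/\ell^s)\). Hecke correspondences are composites of restriction, conjugation by \(\cG\), maps of coefficients and corestriction. All of these are defined on the lifts.
\end{proof}

\begin{remark}
Poincar\'e duality gives lifts of the complexes \(R\Gamma_c(Y_K,M)\) as well. For this, the Tate twist \(A(r)\) is extended to \(\Gpl\) as \(\varepsilon^\pl\).
\end{remark}

\end{document}
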